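\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\fN}{\mathfrak N}
\newcommand{\bD}{\mathbf D}
\newcommand{\bN}{\mathbf N}
\newcommand{\Qp}{\Q_p}
\newcommand{\Fpb}{\overline{\F}_p}
\newcommand{\rbar}{\overline r}
\newcommand{\ebar}{\overline e}
\newcommand{\taubar}{\overline\tau}
\newcommand{\wt}[1]{\widetilde{#1}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Frob}{Frob}

\numberwithin{equation}{subsection}
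\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lm}[equation]{Lemma}
\newtheorem{ithm}{Theorem}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{df}[equation]{Definition}

\begin{document}

\title[On the Ash--Doud--Pollack conjecture]{On the Ash--Doud--Pollack conjecture in the wildly ramified case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that $\rbar:\Gal(\overline\Q/\Q)\to\GL_n(\Fpb)$ is irreducible and odd. Ash, Doud and Pollack conjectured that $\rbar$ occurs in the cohomology of a congruence subgroup of $\SL_n(\Z)$ in every weight on an explicit list. We disprove this for every even $n\ge4$ and every prime $p>\max(30,n^2+n)$. In our examples a predicted weight fails to occur in any degree and at any level prime to $p$. The proof includes a weak form of local-global compatibility at $p$ for torsion classes on $\GL_n$ over $\Q$, which retains the extension classes of the local Galois representation.
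\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and main results}\label{sec:intro}

Let $p$ be an odd prime and let $\rbar:G_\Q\to\GL_n(\Fpb)$ be continuous and irreducible. Assume that $\rbar$ is \emph{odd}: the multiplicities of $1$ and $-1$ as eigenvalues of complex conjugation differ by at most one. For $n=2$, Serre's conjecture gives the level and weight of a modular form from which $\rbar$ arises. Ash and Sinnott \cite{AS} proposed an analogue for all $n$ in niveau one, and Ash, Doud and Pollack \cite{ADP} formulated a conjecture in all niveaux. We begin by recalling the latter.

For a dominant $\lambda\in\Z^n$ let $F(\lambda)$ be the irreducible representation of $\GL_n$ over $\Fpb$ of highest weight $\lambda$. We say that $\rbar$ \emph{occurs in weight $F(\lambda)$} if, for some $N$ prime to $p$ and some Dirichlet character $\epsilon$ modulo $N$, there is a Hecke eigenclass in $H^*(\Gamma_0(N),F(\lambda)\otimes\epsilon)$ whose eigenvalues $a_{\ell,i}$ satisfy
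\begin{equation}\label{eq:attached}
\det(1-\rbar(\Frob_\ell)X)=\sum_{i=0}^n(-1)^i\ell^{i(i-1)/2}a_{\ell,i}X^i\qquad(\ell\nmid Np).
\end{equation}
Here $\Gamma_0(N)\subseteq\SL_n(\Z)$ and the Hecke operators are those of \cite[\S2.1]{ADP}.

The weights are predicted as follows \cite[Definitions 2.18--2.23]{ADP}.
\begin{enumerate}
\item[(a)] Choose a composition series of $\rbar|_{G_{\Qp}}$ and an adapted basis in which inertia acts diagonally on each composition factor.
\item[(b)] For each factor, of dimension $d$ say, write any one of its inertial characters as $\omega_d^{a_1+a_2p+\dots+a_dp^{d-1}}$ with $0\le a_i-a_d\le p-1$. Label the basis vectors of that factor by the $a_i$, taken in decreasing order.
\item[(c)] Reorder the basis in any way that preserves the order within each factor and keeps the action of inertia upper-triangular.\footnote{Definition 2.21 of \cite{ADP} speaks of an upper-triangular action of the decomposition group. For factors of dimension greater than one this can only refer to inertia, and Remark 2.24 of \cite{ADP} states the rule in that form. That remark has a caveat about repeated inertial characters. In our examples the inertial characters are distinct.}
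\end{enumerate}
The resulting sequence of labels $(h_1,\dots,h_n)$ is said to be \emph{derived} from $\rbar$.

\begin{conj}[{\cite[Conjecture 3.1]{ADP}}]
If $(h_1,\dots,h_n)$ is derived from $\rbar$, then $\rbar$ occurs in weight $F(\lambda)$ for some $p$-restricted $\lambda$ with $\lambda_i\equiv h_i-(n-i)\pmod{p-1}$. Moreover, one may take $N$ and $\epsilon$ to be the level and nebentype of $\rbar$.
\end{conj}

When no difference $h_i-h_{i+1}$ is $1$ modulo $p-1$, the $\GL_n(\F_p)$-representation $F(\lambda)$ is unique, and we call the prediction \emph{unambiguous}.

The conjecture is supported by extensive computations for $n=3$, including wildly ramified examples \cite{ADP}. Later work has mostly concerned weights that it omits. Herzig \cite{Her} and Gee--Herzig--Savitt \cite{GHS} predict further weights in the tame case, and Bhatt--Gee--Kisin \cite{BGK} constrain the semisimplified reductions of crystalline representations. The counterexamples of Le--Le Hung--Levin--Morra \cite{LLHLM} to the shadow weight conjecture concern the ``extra weights'' of \cite[Remark 3.4]{ADP}, which are not part of the conjecture above. We know of no earlier example in which a predicted weight fails to occur.

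\begin{ithm}[Thm.\ \ref{thm:main}]\label{intro:main}
Let $n\ge4$ be even and let $p>\max(30,n^2+n)$ be prime. There are infinitely many irreducible odd $\rbar:G_\Q\to\GL_n(\Fpb)$ that do not occur in one of the weights unambiguously predicted for them. In particular, the Ash--Doud--Pollack conjecture is false.
\end{ithm}

Our representations are tensor products of the $p$-torsion of the elliptic curve $y^2=x^3+px+p$ with monomial representations. For $n=4$ and $p=31$, the weight that fails is $F(19,10,1,0)$. The examples use both wild ramification and factors of niveau two. We make no claim about odd $n$, about the predictions in niveau one, or about the weak form of the conjecture, in which the weight is not specified.

Since the conjecture allows torsion classes, a local obstruction to crystalline lifting is not enough to refute it. Local-global compatibility at $p$ for torsion classes has been developed over CM fields \cite{ACC,AHTW}. Over $\Q$ we prove the following statement. The word \emph{generic} refers to a condition on the global image of $\rbar$ (Definition~\ref{df:generic}).

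\begin{ithm}[Thm.\ \ref{thm:lift}]\label{intro:lift}
Let $n\ge2$ and $p>n^2+n$. Suppose that $\rbar:G_\Q\to\GL_n(\Fpb)$ is irreducible and generic and occurs in weight $F(\lambda)$, where $\lambda_n\ge0$ and $\lambda_1-\lambda_n\le p-n+1$. Then $(\rbar\otimes\omega)|_{G_{\Qp}}$ is a subquotient of the reduction of a lattice in a crystalline representation with Hodge--Tate weights $0$ and $\pm(\lambda_i+n+1-i)$, $1\le i\le n$.
\end{ithm}

\subsection{Methods}

The defect in the recipe is that step (c) does not record which digit belongs to which embedding of $\F_{p^2}$. Two factors of niveau two can therefore be interleaved in an order that looks compatible with their extension class, although in one embedding the digit of the subrepresentation is smaller than that of the quotient.

In Section~\ref{sec:local} we turn this into an obstruction using Wach modules. We filter the reduction of the integral module according to the Galois representation, determine the pieces of rank one, and show that an extension of rank two must split. Herzig, Le and Morra use this technique with Breuil modules to eliminate tame types for $\GL_3$ \cite[\S\S2.4, 2.6]{HLM}. We determine the pieces of rank one by a congruence modulo $p$ with the Hodge--Tate weights. Such congruences are known for Breuil--Kisin modules \cite{GL,BGK}, and we include a short proof of the version we need.

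Theorem~\ref{intro:lift} is proved in Section~\ref{sec:global}. Following \cite{NT,ACC}, we move the class into the middle degree of the boundary of a Shimura variety, here a Hilbert--Siegel variety. The degree shifting of \cite{ACC} requires auxiliary places above $p$. We create them with the cyclic base change of degree $p$ of Treumann--Venkatesh \cite{TV}, which we carry out with non-trivial coefficients. The vanishing theorem of Yang--Zhu \cite{YZ} then lifts the class to characteristic zero. Like \cite{Sch}, the argument uses Arthur's classification for symplectic groups \cite{Art}, whose outstanding inputs are supplied in \cite{AGIKMS,HD}.

Section~\ref{sec:examples} constructs the examples.

\subsection{Notation}

We write $G_L$ for the absolute Galois group of a field $L$, and $I_p\subset G_{\Qp}$ for inertia. Frobenius elements are arithmetic. The cyclotomic character has Hodge--Tate weight $1$, and $\omega$ is its reduction. We write $\omega_d$ for a fundamental character of niveau $d$, and $\Q_{p^2}$ for the unramified quadratic extension of $\Qp$. The ring $\cO$ is the ring of integers of a sufficiently large finite extension of $\Qp$, with uniformizer $\varpi$ and residue field $\F\supseteq\F_{p^2}$.

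\section{The local obstruction}\label{sec:local}

The aim of this section is Theorem~\ref{thm:local}, which excludes a four-dimensional representation from the reductions of certain crystalline representations of arbitrary dimension. We fix an integer $B\le p-2$ and a set of integers $\cH\subseteq[-B,B]$. We also fix an $\cO$-lattice $T$ in a crystalline representation of $G_{\Qp}$ whose Hodge--Tate weights lie in $\cH$, and put $\overline T=T/\varpi T$.

\subsection{Wach modules}

Let $\Gamma=\Gal(\Qp(\mu_{p^\infty})/\Qp)=\Z_p^\times$, and let $\gamma$ be the element $1+p$. The ring $\cO[[\pi]]$ has $\cO$-linear actions of $\varphi$ and $\Gamma$, with $\varphi(1+\pi)=(1+\pi)^p$ and $\gamma(1+\pi)=(1+\pi)^{1+p}$. Put $q=\varphi(\pi)/\pi$.

By \cite[\S\S II.1, III.4]{Ber}, the $(\varphi,\Gamma)$-module of $T$ is obtained by extension of scalars from a finite free $\cO[[\pi]]$-module $\bN$, the Wach module, with the following properties. The group $\Gamma$ preserves $\bN$ and acts trivially on $\bN/\pi\bN$. The Frobenius identifies $\varphi^*\bN[1/q]$ with $\bN[1/q]$. At the prime $(q)$, the elementary divisors of $\varphi^*\bN$ relative to $\bN$ are the $q^{-h}$, where $h$ runs through the Hodge--Tate weights.

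The invariants of $\F_p^\times\subset\Gamma$ in $\cO[[\pi]]$ are $\cO[[z]]$, where
\[ z=\sum_{c\in\F_p}(1+\pi)^{[c]}-p. \]
The element $z+p$ is a unit multiple of $q$, and $z\equiv\pi^{p-1}\pmod{(p,\pi^p)}$. Since $\gamma(\pi)\equiv\pi+\pi^p+\pi^{p+1}\pmod p$, in $\F[[z]]$ we have
\begin{equation}\label{eq:z}
\varphi(z)=z^p,\qquad \gamma(z)\equiv z-z^2\pmod{z^3}.
\end{equation}

For a mod $p$ representation $V$ of $G_{\Qp}$ or $G_{\Q_{p^2}}$, let $\bD(V)$ denote the $\F_p^\times$-invariants in its $(\varphi,\Gamma)$-module. This is the $(\varphi,\gamma)$-module of $V$ for the cyclotomic $\Z_p$-extension. As $\F_p^\times$ has order prime to $p$, it fixes some basis of $\bN$. This basis spans an $\F[[z]]$-lattice $\fN\subset\bD(\overline T)$. Let $P$ and $G$ be the matrices of $\varphi$ and $\gamma$ in a basis of $\fN$.

\begin{lm}\label{lm:wach}
The matrices $z^BP$ and $z^BP^{-1}$ have entries in $\F[[z]]$. We have $G=1+zH$ with $H$ integral, and each eigenvalue of $H(0)$ is the reduction of $-h$ for some $h\in\cH$.
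\end{lm}

\begin{proof}
The statements are independent of the basis. We use an $\F_p^\times$-invariant basis of $\bN$ and work first over $\cO[[z]]$. The description of the elementary divisors shows that $(z+p)^BP^{\pm1}$ are integral. The triviality of the action on $\bN/\pi\bN$ gives $G=1+zH$.

Localize at $(q)$. The element $\gamma$ acts trivially on the residue field and by $1+p$ on $(q)/(q^2)$. It acts trivially on $\varphi^*\bN/q\varphi^*\bN$, because $q$ divides $\varphi(\pi)$. Filter $\bN/q\bN$ by the images of $\bN\cap q^j\varphi^*\bN$. The $j$-th graded piece is non-zero only if $j$ is a Hodge--Tate weight, and $\gamma$ acts on it by $(1+p)^j$. So the eigenvalues of $H(-p)$ are of the form
\[ \frac{(1+p)^h-1}{-p}\equiv-h\pmod p,\qquad h\in\cH. \]
Now reduce modulo $\varpi$.
\end{proof}

\subsection{Subquotients of rank one and two}

The module $\bD(\overline T|_{G_{\Q_{p^2}}})$ is a sum of two copies of $\bD(\overline T)$, indexed by $j\in\Z/2\Z$. They are preserved by $\gamma$ and interchanged by $\varphi$. Each subquotient $V$ of $\overline T|_{G_{\Q_{p^2}}}$ inherits a lattice $\fN(V)=\fN(V)_0\oplus\fN(V)_1$, by intersection and projection. In adapted bases all matrices are block triangular. Thus the conclusions of Lemma~\ref{lm:wach} hold for both components of $\fN(V)$.

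Consider any lattice in the module $\bD(\chi)$ of a character $\chi$ of $G_{\Q_{p^2}}$, with basis $e_0,e_1$. Its \emph{exponents} are the integers $(x_0,x_1)$ defined by
\[ \varphi(e_{j-1})\in z^{-x_j}\F[[z]]^\times e_j. \]
The lattice with basis $z^{c_0}e_0,z^{c_1}e_1$ has exponents
\begin{equation}\label{eq:change}
(x_0+c_0-pc_1,\ x_1+c_1-pc_0).
\end{equation}
In particular, a lattice in $\bD(\chi)$ is determined by its exponents. With a suitable fixed choice of $\omega_2$, the standard description of \'etale $\varphi$-modules of rank one gives
\begin{equation}\label{eq:char}
\chi|_{I_p}=\omega_2^{x_0+px_1}.
\end{equation}

\begin{df}
An element $X\in\cH$ is \emph{isolated} if no element of $\cH$ is congruent to $X+1$ or $X-1$ modulo $p$.
\end{df}

\begin{lm}\label{lm:rank1}
Let $\chi$ be a subquotient of rank one, and let $(x_0,x_1)$ be the exponents of $\fN(\chi)$. Then $\gamma(e_j)\equiv(1-x_jz)e_j\pmod{z^2}$. If $\chi|_{I_p}=\omega_2^{X_0+pX_1}$ with $X_0,X_1\in\cH$ isolated, then $(x_0,x_1)=(X_0,X_1)$.
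\end{lm}

\begin{proof}
Write $\varphi(e_{j-1})=P_je_j$ and $\gamma(e_j)=G_je_j$. Then $G_j\gamma(P_j)=P_j\varphi(G_{j-1})$. We have $\varphi(G_{j-1})\equiv1\pmod{z^p}$, and \eqref{eq:z} gives $\gamma(P_j)/P_j\equiv1+x_jz\pmod{z^2}$. This proves the first claim. By Lemma~\ref{lm:wach}, it follows that $|x_j|\le B$ and that $x_j$ is congruent modulo $p$ to an element of $\cH$.

By \eqref{eq:char} there is an integer $k$ with $(x_0-X_0)+p(x_1-X_1)=k(p^2-1)$. The left side has absolute value at most $2B(p+1)<2(p^2-1)$, so $|k|\le1$. Since $x_0\equiv X_0-k\pmod p$ and $X_0$ is isolated, $k=0$. The same argument for $\chi^p$ gives $(x_1-X_1)+p(x_0-X_0)=0$, and the second claim follows.
\end{proof}

An extension $0\to\chi\to V\to\chi'\to0$ has a class in the cokernel of $\varphi-1$ on $\bD(\chi/\chi')$. It is represented by $(\varphi-1)S$, where $S$ is any linear section of $\bD(V)\to\bD(\chi')$.

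\begin{lm}\label{lm:rank2}
Suppose that $V$ is a subquotient of $\overline T|_{G_{\Q_{p^2}}}$ and that the exponents $(x_0,x_1)$ of $\fN(\chi)$ and $(x'_0,x'_1)$ of $\fN(\chi')$ are all positive. Then the class of $V$ has a representative in the lattice $\Hom(\fN(\chi'),\fN(\chi))$.
\end{lm}

\begin{proof}
Choose bases $e_j,f_j$ of $\fN(V)_j$ with $e_j$ spanning $\fN(\chi)_j$, and write
\[ \varphi(e_{j-1})=P_je_j,\qquad \varphi(f_{j-1})=b_je_j+P'_jf_j. \]
Here $P_j$ and $P'_j$ have poles of orders $x_j$ and $x'_j$. The class is represented by the maps $f_j\mapsto(b_j/P'_j)e_j$. So it suffices to arrange that each $b_j$ has a pole of order at most $x'_j$.

Write $\gamma(e_j)=G_je_j$ and $\gamma(f_j)=c_je_j+G'_jf_j$. Then $c_j\equiv0$ and $G'_j\equiv1$ modulo $z$. The relation $\gamma\varphi(f_{j-1})=\varphi\gamma(f_{j-1})$ gives
\[ G_j\gamma(b_j)-b_j\varphi(G'_{j-1})=P_j\varphi(c_{j-1})-\gamma(P'_j)c_j\ \in\ z^{1-x'_j}\F[[z]]. \]
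Suppose that $b_j$ has leading term $\beta z^{-k}$ with $k>x'_j$. By \eqref{eq:z} and Lemma~\ref{lm:rank1}, the coefficient of $z^{1-k}$ on the left is $(k-x_j)\beta$. Hence $k\equiv x_j\pmod p$. Both integers lie in $[1,B]$, so $k=x_j$.

We can therefore lower the order of the pole of $b_j$ by subtracting a constant multiple of $e_{j-1}$ from $f_{j-1}$. The new order is not $x_j$, so by the same argument it is at most $x'_j$. This change of basis alters $b_{j-1}$ by a constant multiple of $P'_{j-1}$. Thus we can treat $j=0$ and $j=1$ in turn.
\end{proof}

\subsection{Elimination of a tensor product}

\begin{thm}\label{thm:local}
Let $0<s<p-1$ and $a=p+2-s$. Suppose that $2$, $4$, $a+2$ and $s+3$ are isolated elements of $\cH$. Let $\ebar$ and $\taubar_0$ be two-dimensional representations of $G_{\Qp}$ with
\[ \ebar|_{I_p}\cong\begin{pmatrix}\omega^s&*\\&1\end{pmatrix}\ \text{non-split},\qquad \taubar_0|_{I_p}\cong\omega_2^a\oplus\omega_2^{pa}, \]
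and with $\taubar_0$ irreducible. Then $\ebar\otimes\taubar_0\otimes\omega^2$ is not a subquotient of $\overline T$.
\end{thm}

\begin{proof}
Suppose that it is. The representation $\ebar$ is an extension of two characters. Let $\theta$ be their ratio, an unramified twist of $\omega^s$, and let $c\in H^1(G_{\Qp},\theta)$ be the non-zero extension class.

On $G_{\Q_{p^2}}$ the tensor product is a sum $V\oplus V'$ of two twists of $\ebar$. Using $a+s=p+2$, we find
\[ V|_{I_p}\cong\begin{pmatrix}\omega_2^{4+p(s+3)}&*\\&\omega_2^{(a+2)+2p}\end{pmatrix},\qquad
V'|_{I_p}\cong\begin{pmatrix}\omega_2^{(s+3)+4p}&*\\&\omega_2^{2+p(a+2)}\end{pmatrix}. \]
Lemma~\ref{lm:rank1} shows that the displayed digits are the exponents of the inherited lattices. By Lemma~\ref{lm:rank2}, the image of $c$ in the cokernel of $\varphi-1$ on $\bD(\theta|_{G_{\Q_{p^2}}})$ has representatives $y\in\Lambda$ and $y'\in\Lambda'$. Here $\Lambda$ and $\Lambda'$ are the lattices with exponents $(s-p,s+1)$ and $(s+1,s-p)$.

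By \eqref{eq:change}, there is a lattice $\Lambda^\circ=\langle g_0,g_1\rangle$ with exponents $(s,s)$, and
\[ \Lambda=\langle g_0,zg_1\rangle,\qquad\Lambda'=\langle zg_0,g_1\rangle. \]
If an element has valuation $k$ relative to $\Lambda^\circ$, then its image under $\varphi$ has valuation $pk-s$. This is less than $k$ if $k\le0$, and greater than $k$ if $k\ge1$.

Write $y-y'=(\varphi-1)w$. Since $y-y'\in\Lambda^\circ$, the first inequality forces $w\in z\Lambda^\circ$. Hence $y\equiv y'\pmod{z\Lambda^\circ}$, and so $y\in\Lambda\cap\Lambda'=z\Lambda^\circ$. By the second inequality, $\varphi-1$ is bijective on $z\Lambda^\circ$. Thus the class of $y$ is zero.

This says that $c$ vanishes on $G_{L_\infty}$, where $L_\infty$ is the cyclotomic $\Z_p$-extension of $\Q_{p^2}$. But $L_\infty/\Qp$ is Galois and $\theta$ is non-trivial on $G_{L_\infty}$. Inflation-restriction gives $c=0$, a contradiction.
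\end{proof}

\section{Local-global compatibility for torsion classes}\label{sec:global}

In this section we prove Theorem~\ref{intro:lift} of the introduction.

\subsection{The setup}\label{sec:setup}

\begin{df}\label{df:generic}
A representation $\rbar:G_\Q\to\GL_n(\Fpb)$ is \emph{generic} if there is $g\in G_\Q$ with the following property. If $t_1,\dots,t_n$ are the eigenvalues of $(\rbar\otimes\omega)(g)$, then none of the elements $t_i^{\pm1}$ and $t_i^{\pm1}t_j^{\pm1}$ ($i\ne j$) equals $\pm\omega(g)$.
\end{df}

\begin{thm}\label{thm:lift}
Let $n\ge2$ and $p>n^2+n$. Suppose that $\rbar$ is irreducible and generic and occurs in weight $V=F(\lambda)$, where $\lambda_n\ge0$ and $\lambda_1-\lambda_n\le p-n+1$. Then there is a lattice $T$ in a crystalline representation of $G_{\Qp}$, with Hodge--Tate weights $0$ and $\pm(\lambda_i+n+1-i)$, such that $(\rbar\otimes\omega)|_{G_{\Qp}}$ is a subquotient of $T/\varpi T$.
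\end{thm}

We keep these hypotheses throughout the section, and put $\delta=n(n+1)/2$. For a totally real field $F$ and a compact open subgroup $K$, let
\[ X^F=\GL_n(F\otimes\R)/\mathrm O_n(F\otimes\R)\R_{>0},\qquad X^F_K=\GL_n(F)\backslash(X^F\times\GL_n(\A_F^\infty))/K. \]
A representation of the component of $K$ at $p$ defines a local system on $X^F_K$. We write $K(\n)$ for the principal congruence subgroup of level $\n$.

We may assume that
\begin{equation}\label{eq:start}
H^*(X^\Q_{K(N)},V)\ \text{contains an eigenclass satisfying \eqref{eq:attached}}
\end{equation}
for some $N\ge3$ prime to $p$ with $K(N)$ neat. Indeed, the adelic description of group cohomology and the Hochschild--Serre spectral sequence give such a class on the double cover obtained by using $\mathrm{SO}_n$ in place of $\mathrm O_n$. We can take it to be invariant or anti-invariant under the covering involution. In the second case we twist by an odd quadratic character $\chi$ with $\chi(p)=1$, and enlarge $N$. This affects neither the hypotheses nor the conclusion of the theorem.

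Choose a prime $\ell_0\nmid N$ that splits completely in $\Q(\zeta_p,p^{1/p})$. From now on $F$ is the subfield of degree $p$ of $\Q(\zeta_{\ell_0})$. It is totally real, and $p$ splits completely in it. It is totally ramified at $\ell_0$, so $G_F$ and $G_\Q$ have the same image under $\rbar\oplus\omega$.

Let $\cP$ be the set of primes of $F$ above the primes $\ell\nmid2Np$ that split completely in $F$. It has density one. Let $\T$ and $\wt\T$ be the spherical Hecke algebras over $\cO$ of $\GL_n$ and $\Sp_{2n}$ at the primes in $\cP$. Let $\m\subset\T$ be the maximal ideal attached to $\rbar|_{G_F}$ as in \eqref{eq:attached}.

Let $P=MU\subset\Sp_{2n}$ be the Siegel parabolic, where $M=\GL_n$ acts on $U$ by the symmetric square. Let $\wt\m$ be the preimage of $\m$ under the unnormalized Satake transform $\wt\T\to\T$. The modulus character of $P$ is $|\det|^{n+1}$. So the Satake parameters of $\wt\m$ in $\mathrm{SO}_{2n+1}$ have the same eigenvalues as Frobenius elements on
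\begin{equation}\label{eq:big}
\big((\rbar\otimes\omega)\oplus1\oplus(\rbar\otimes\omega)^\vee\big)|_{G_F}.
\end{equation}

We will use three external results.

\begin{enumerate}
\item[(A)] \cite[Theorem 4.3.1, Corollaries 5.1.11 and 5.4.3]{Sch}. Every system of Hecke eigenvalues in the mod $p$ cohomology, with or without compact supports, of a locally symmetric space for $\GL_k$ or $\Sp_{2k}$ over $F$ has an attached semisimple representation of $G_F$, of dimension $k$ or $2k+1$ respectively.

\item[(B)] \cite[Theorem 1.5]{YZ}. Consider a Shimura variety of abelian type and dimension $d$, with neat level that is hyperspecial at an odd prime $\ell\ne p$ where the group is split. Suppose that $p$ exceeds the Coxeter numbers of the simple factors. Let $\xi$ be a mod $p$ Satake parameter at $\ell$ on which no root of the dual group takes the value $\ell$. Then the $\Fpb$-cohomology localized at $\xi$ vanishes in degrees less than $d$.

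\item[(C)] Let $\Pi$ be a discrete automorphic representation of $\Sp_{2n}(\A_F)$ that is cohomological for an algebraic representation with highest weights $(\mu_u)_{u|p}$. There is a representation $G_F\to\GL_{2n+1}(\overline\Q_p)$ matching the Satake parameters of $\Pi$ at almost all places. If $\Pi$ is unramified at $u|p$, this representation is crystalline at $u$, with Hodge--Tate weights $0$ and $\pm(\mu_{u,i}+n+1-i)$.
\end{enumerate}

Statement (C) follows from \cite[Theorem 1.5.2]{Art} by applying \cite[Theorem 2.1.1]{BLGGT} to the self-dual cuspidal constituents of the Arthur parameter, as in \cite[\S5.1]{Sch}. These constituents are unramified wherever $\Pi$ is, by \cite[Lemma 4.1.1]{Tai}.

\subsection{Cyclic base change}

Let $V^{\otimes p}$ denote the tensor product of one copy of $V$ for each place of $F$ above $p$. For trivial coefficients, the next result is a case of the main theorem of \cite{TV}.

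\begin{prop}\label{prop:smith}
We have $H^*(X^F_{K(N)},V^{\otimes p})_\m\ne0$.
\end{prop}

\begin{proof}
Let $\sigma$ generate $\Gal(F/\Q)$. For a manifold $Y$ with an action of $\sigma$ and an equivariant local system, write $\widehat H^*(Y)$ for the Tate hypercohomology of $\langle\sigma\rangle$ with coefficients in the cochains of $Y$. It vanishes for free actions, and restriction to $Y^\sigma$ is an isomorphism. Each $\widehat H^k(Y)$ has a finite filtration whose graded pieces are subquotients of the ordinary cohomology. This filtration is compatible with equivariant correspondences.

Put $X=X^\Q_{K(N)}$. We compare $Y_1=X^F_{K(N)}$, with coefficients $V^{\otimes p}$, and $Y_2=X^p$, with coefficients $V^{\boxtimes p}$ and $\sigma$ permuting the factors.

\emph{Step 1: fixed points.} Clearly $Y_2^\sigma=X$. The group $\Delta=\GL_n(F)\times K(N)$ acts freely on $X^F\times\GL_n(\A_F^\infty)$, with quotient $Y_1$. So each point of $Y_1^\sigma$ defines a class in $H^1(\langle\sigma\rangle,\Delta)$, and this class is locally constant. The locus where it is trivial is the quotient of $(X^F\times\GL_n(\A_F^\infty))^\sigma$ by $\Delta^\sigma$, which is $X$. Thus $X$ is open and closed in $Y_1^\sigma$. Both local systems restrict on $X$ to $V^{\otimes p}$, with $\sigma$ permuting the factors. We obtain maps
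\begin{equation}\label{eq:tate}
\widehat H^*(Y_1)\twoheadrightarrow\widehat H^*(X)\xleftarrow{\ \sim\ }\widehat H^*(Y_2).
\end{equation}

\emph{Step 2: Hecke operators.} Let $\ell$ lie below a prime in $\cP$, let $1\le i\le n$, and let $0\le j<p$. The operator $T_{\ell,i}+j$ on $X$ comes from the disjoint union of the usual correspondence with $j$ copies of the identity. Let $\Sigma$ be a fibre of this correspondence.

Let $t_{\ell,i,j}$ be the operator $\prod_{w|\ell}(T_{w,i}+j)$ on $Y_1$, and $(T_{\ell,i}+j)^{\otimes p}$ on $Y_2$. In each case it comes from an equivariant correspondence whose fibre over a point of $X$ is $\Sigma^p$, with the cyclic action. The fixed points in these fibres form the correspondence defining $T_{\ell,i}+j$. The remaining points form a free $\sigma$-space, so they contribute zero on Tate cohomology. Hence both maps in \eqref{eq:tate} intertwine $t_{\ell,i,j}$ with $T_{\ell,i}+j$.

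\emph{Step 3: eigenvalues.} By the K\"unneth formula, $\widehat H^*(Y_2)$ is the Tate hypercohomology of $C^{\otimes p}$, where $C=R\Gamma(X,V)$. Let $x$ be a cocycle representing the eigenclass \eqref{eq:start}. As in the construction of Steenrod powers, the Tate class of $x^{\otimes p}$ depends only on the cohomology class of $x$. It is non-zero: choose a cycle pairing to $1$ with $x$, and pair with its $p$-th tensor power. Thus it is an eigenvector for each $t_{\ell,i,j}$, with eigenvalue $(a_{\ell,i}+j)^p$.

By \eqref{eq:tate}, these eigenvalues occur in a subquotient of $H^*(Y_1,V^{\otimes p})$. So this space supports a system of eigenvalues $b_{w,i}$ for $\T$ such that
\[ \prod_{w|\ell}(b_{w,i}+j)=(a_{\ell,i}+j)^p\qquad(j\in\F_p). \]
Both sides are monic polynomials of degree $p$ in $j$, and they agree at $p$ points. They are therefore equal, and $b_{w,i}=a_{\ell,i}$ for all $w|\ell$.
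\end{proof}

Fix a place $v|p$ of $F$. Put $\n=N\prod_{u|p,\,u\ne v}u$, $K=K(\n)$ and $X_K=X_K^F$. We regard $V$ as a representation of $K$ through the place $v$. The group $K$ acts trivially on the other factors of $V^{\otimes p}$. So Proposition~\ref{prop:smith} and Hochschild--Serre give $H^*(X_K,V)_\m\ne0$. Let $i_0$ be the largest degree in which this group is non-zero.

\begin{lm}\label{lm:degree}
We have $2\delta\le i_0<p\delta$.
\end{lm}

\begin{proof}
The dimension of $X_K$ is $p\delta-1$. Since $p-1\ge2\delta$, it suffices to prove that $i_0\ge p-1$.

Let $E$ be the group of units congruent to $1$ modulo $\n$, and let $E_0$ be the subgroup of those also congruent to $1$ modulo $v$. Taking absolute values embeds both as lattices in $Z=(F\otimes\R)_{>0}/\R_{>0}\cong\R^{p-1}$. The index $[E:E_0]$ divides $p-1$. The torus $Z/E_0$ acts through the centre on $X_K$ and on the local system $V$. Slant product with a basis of its first homology gives operators $\iota_1,\dots,\iota_{p-1}$ of degree $-1$, which are graded derivations for cup products.

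The determinant maps $X_K$ to a compact abelian Lie group with identity component $Z/E$. The torus $Z/E_0$ acts on this group through the $n$-th power map, an isogeny of degree prime to $p$. Hence there are translation-invariant classes of degree one whose pullbacks $\xi_1,\dots,\xi_{p-1}\in H^1(X_K,\F)$ are dual to the $\iota_k$. As operators, $\iota_k\xi_l+\xi_l\iota_k$ is $1$ if $k=l$ and $0$ otherwise.

By translation invariance, cup product with $\xi_l$ commutes with $\T$. So a non-zero $x\in H^{i_0}(X_K,V)_\m$ is killed by every $\xi_l$. The relations then give
\[ \xi_1\cdots\xi_{p-1}\,\iota_{p-1}\cdots\iota_1x=x. \]
Thus $\iota_{p-1}\cdots\iota_1x$ is a non-zero class of degree $i_0-(p-1)$.
\end{proof}

\subsection{The boundary of the Hilbert--Siegel variety}

Let $\wt K\subset\Sp_{2n}(\A_F^\infty)$ be the principal congruence subgroup of level $\n$, so that $\wt K\cap M=K$. Let $\wt X$ be the corresponding locally symmetric space. It is a complex manifold of dimension $d=p\delta$. Let $\partial\wt X$ be its Borel--Serre boundary and $\wt X_P\subset\partial\wt X$ the open stratum belonging to $P$. We use the description of the strata and their Hecke actions in \cite[\S3]{NT}.

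Fix a second place $v'|p$. Put $\mu_v=\lambda$ and $\mu_{v'}=(2\delta+1,0,\dots,0)$, and put $\mu_u=0$ at the other $p-2$ places above $p$. Let $\wt V_u$ be the dual Weyl module of $\Sp_{2n}$ over $\cO$ of highest weight $\mu_u$, and let $\wt V=\bigotimes_{u|p}\wt V_u$.

\begin{lm}\label{lm:strata}
The natural maps
\[ H_c^*(X_K,V)_\m\to H^*(X_K,V)_\m,\qquad H_c^*(\wt X_P,\wt V)_{\wt\m}\to H^*(\partial\wt X,\wt V)_{\wt\m} \]
are isomorphisms.
\end{lm}

\begin{proof}
We argue as in \cite[Theorem 2.4.2]{ACC}. It is enough to show that the localized cohomology with compact supports of every other boundary stratum vanishes. Suppose that it does not. By Nakayama's lemma and Hochschild--Serre, our eigenvalues are then the Satake transform of eigenvalues in the mod $p$ cohomology of the corresponding Levi subgroup, with constant coefficients and at some deeper level. Apply the K\"unneth formula and (A).

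In the first case we find that $\rbar|_{G_F}$ is reducible, which is false. In the second case the Levi subgroup has a factor $\GL_k$ with $0<k<n$. So \eqref{eq:big} contains $\rho\oplus\rho^\vee$ for some $\rho$ of dimension $k$. This is impossible, as its irreducible constituents have dimensions $n$, $1$ and $n$.
\end{proof}

\begin{prop}\label{prop:boundary}
The $\cO$-module $H^d(\partial\wt X,\wt V)_{\wt\m}$ is non-zero and torsion.
\end{prop}

\begin{proof}
By Lemma~\ref{lm:strata} we may work with $H^d_c(\wt X_P,\wt V)_{\wt\m}$.

\emph{Non-vanishing.} For $u|p$ let $U_u=\wt K_u\cap U(F_u)\cong\Z_p^\delta$. The part of $\wt X_P$ belonging to the identity double coset in $P(\A_F^\infty)\backslash\Sp_{2n}(\A_F^\infty)/\wt K$ is a torus bundle over $X_K$. It contributes to $R\Gamma_c(\wt X_P,\wt V)$ the Hecke-stable direct summand
\begin{equation}\label{eq:summand}
R\Gamma_c\Big(X_K,\bigotimes_{u|p}R\Gamma(U_u,\wt V_u)\Big),
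\end{equation}
on which $\wt\T$ acts through the Satake transform. The tensor product is derived.

For $u\in\{v,v'\}$, let $W_u$ be the summand of $\wt V_u$ of highest weight for the centre of $M$. It is fixed by $U$. The composite
\[ W_u\to R\Gamma(U_u,\wt V_u)\to\wt V_u\to W_u \]
is the identity. So $W_u$ is a $K_u$-equivariant direct summand of $R\Gamma(U_u,\wt V_u)$ in the derived category. Moreover, $W_v$ is a lattice in the irreducible representation of $M$ of highest weight $\lambda$. As $\lambda$ lies in the closure of the lowest alcove, $W_v/\varpi\cong V$.

At the other places the coefficients are trivial. Scalar multiplication by $\mu_{p-1}$ on $U_u$ commutes with $K_u$. It acts on the groups $H^j(U_u,\cO)$, $0\le j\le\delta$, by distinct characters, because $\delta<p-1$. Hence $R\Gamma(U_u,\cO)$ is equivariantly the direct sum of its shifted cohomology groups.

Put $j=d-i_0$. By Lemma~\ref{lm:degree} we have $0<j\le(p-2)\delta$. So
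\[ W=W_v\otimes W_{v'}\otimes H^j\Big(\prod_{u\ne v,v'}U_u,\cO\Big) \]
is a non-zero free $\cO$-module, and $H_c^{i_0}(X_K,W)$ is a direct summand of the cohomology of \eqref{eq:summand} in degree $d$. The groups $K_u$ with $u\ne v$ act trivially on $W/\varpi$, which is therefore a sum of copies of $V$. By Lemma~\ref{lm:strata}, the group $H_c^i(X_K,W/\varpi)_\m$ is non-zero for $i=i_0$ and zero for $i=i_0+1$. Nakayama's lemma gives $H_c^{i_0+1}(X_K,W)_\m=0$. Thus $H_c^{i_0}(X_K,W)_\m$ surjects onto $H_c^{i_0}(X_K,W/\varpi)_\m$ and is non-zero.

\emph{Torsion.} By Kostant's theorem, a scalar $x\in M(F)$ acts on each irreducible constituent of $H^*(\operatorname{Lie}U,\wt V[1/p])$ by $\prod_{u|p}x_u^{k_u-\delta}$, where
\[ k_u=\sum_{i=1}^n\pm(\mu_{u,i}+n+1-i) \]
for some choice of signs. We have $|k_{v'}|>\delta$, whereas $|k_u|\le\delta$ when $\mu_u=0$. So the $k_u$ are not all equal. By Dirichlet's unit theorem, this character is non-trivial on every subgroup of finite index in $\cO_F^\times$.

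Each arithmetic subgroup of $M(F)$ thus has a central element acting on the constituent by a scalar other than $1$. So the constituent has no cohomology, and by Poincar\'e duality it has none with compact supports either. The Leray spectral sequence gives $H_c^*(\wt X_P,\wt V[1/p])=0$.
\end{proof}

\subsection{Lifting to characteristic zero}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
By genericity and the Chebotarev theorem, there is a prime $\ell$ below $\cP$ such that, for all $w|\ell$, no root of $\mathrm{SO}_{2n+1}$ takes the value $\ell$ on the Satake parameter of $\wt\m$ at $w$.

Consider the subgroup of $\operatorname{Res}_{F/\Q}\mathrm{GSp}_{2n}$ with rational similitude factor. The cover of $\wt X$ of principal level $Np$ is a connected component of one of its Shimura varieties, and $\wt\T$ preserves this component. Any extension of our Satake parameter at $\ell$ to this group has the same values on roots. Since $p>2n$, statement (B) applies. By Hochschild--Serre,
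\[ H^i(\wt X,\wt V/\varpi)_{\wt\m}=H^i(\wt X,\wt V^\vee/\varpi)_{\wt\m}=0\qquad(i<d). \]
The first vanishing shows that $H^d(\wt X,\wt V)_{\wt\m}$ is torsion-free. Spherical double cosets of $\Sp_{2n}$ are stable under inversion. So the second vanishing, Poincar\'e duality and Nakayama's lemma give $H_c^{d+1}(\wt X,\wt V)_{\wt\m}=0$. We obtain an exact sequence
\[ H_c^d(\wt X,\wt V)_{\wt\m}\to H^d(\wt X,\wt V)_{\wt\m}\to H^d(\partial\wt X,\wt V)_{\wt\m}\to0. \]

By Proposition~\ref{prop:boundary}, the middle term is non-zero after inverting $p$, and it then consists of interior classes. Interior classes are represented by square-integrable harmonic forms. Hence there is a discrete automorphic representation $\Pi$, cohomological for $\wt V$ and with $\wt K$-fixed vectors, whose Hecke eigenvalues lift $\wt\m$. In particular, $\Pi$ is unramified at $v$.

Let $T$ be a $G_F$-stable lattice in the representation given by (C). By the Chebotarev and Brauer--Nesbitt theorems, the semisimplification of $T/\varpi T$ is \eqref{eq:big}. Since $(\rbar\otimes\omega)|_{G_F}$ is irreducible, it is a subquotient of $T/\varpi T$ itself. Now restrict to $G_{F_v}=G_{\Qp}$.
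\end{proof}

\section{The counterexamples}\label{sec:examples}

We now prove Theorem~\ref{intro:main}. Let $n=2m\ge4$ and $p>\max(30,n^2+n)$. Write $p=6\alpha\pm1$, and put
\[ s=p-2\alpha,\qquad a=2\alpha+2=p+2-s. \]
Our bound on $p$ implies $p>3n+16$, and hence $2\alpha>n+5$.

\subsection{An elliptic curve}

Let $A/\Q$ be the elliptic curve $y^2=x^3+px+p$, and put $\ebar=A[p]\otimes\omega^{-\alpha}$. The local calculation below is a case of results of Kraus \cite{Kr}.

\begin{lm}\label{lm:curve}
The restriction $\ebar|_{I_p}$ is a non-split extension of $1$ by $\omega^s$. The image of $G_\Q$ on $A[p]$ is $\GL_2(\F_p)$.
\end{lm}

\begin{proof}
Let $\varrho^6=p$, and normalize valuations so that $p$ has valuation $1$. Substituting $x=\varrho^2X$ and $y=\varrho^3Y$ gives the model
\[ Y^2=X^3+bX+1,\qquad b=\varrho^2, \]
which has good reduction. With $b$ regarded as a variable, this is the universal deformation of its special fibre. Its formal parameter is $-X/Y=\varrho\cdot(-x/y)$.

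Suppose that $p=6\alpha+1$. The special fibre is ordinary. On the non-zero $p$-torsion points of the formal group, $X/Y$ has valuation $1/(p-1)$. The fibre $b=0$ has complex multiplication and is the canonical lift. So the Serre--Tate parameter is $1$ plus an element of valuation $1/3$. It is not a $p$-th power in $W(\Fpb)[1/p](\varrho)$, and hence $A[p]$ is wildly ramified.

Suppose that $p=6\alpha-1$. The special fibre is supersingular. The Hasse invariant has a simple zero at $b=0$, so it has valuation $1/3$. The Newton polygon of multiplication by $p$ has vertices $(1,1)$, $(p,1/3)$ and $(p^2,0)$. Thus $X/Y$ has valuation $2/(3(p-1))$ on the non-zero points of a subgroup of order $p$, and valuation $1/(3p(p-1))$ on the other $p$-torsion points. Again $A[p]$ is wildly ramified.

In both cases we have found a $G_{\Qp}$-stable subgroup of order $p$ on whose non-zero points $x/y$ has valuation $(1-\alpha)/(p-1)$. On this subgroup $x/y$ is additive modulo elements of larger valuation. So inertia acts on it by $\omega^{1-\alpha}$, and on the quotient by $\omega^\alpha$. Since $s\equiv1-2\alpha\pmod{p-1}$, the first claim follows.

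The $j$-invariant $6912p/(4p+27)$ does not lie in $\Z[1/2]$. So $A[p]$ is irreducible, by \cite[Corollary 4.4]{Maz}. The image contains an element of order $p$, and therefore contains $\SL_2(\F_p)$. The determinant is surjective.
\end{proof}

\subsection{The global representation}

Let $C=\{4,6,\dots,n-2\}$. This set has $m-2$ elements and is empty if $n=4$. Choose a number field $L$ of degree $m$ in which $p$ is unramified, with one prime $\mathfrak p$ of degree two and primes $\mathfrak p_c$ ($c\in C$) of degree one.

Choose a prime $t>4n^2$ different from $p$. Choose a prime $\ell_1\equiv1\pmod t$ that splits completely in $L$ and at which $A$ has good reduction. By the Grunwald--Wang theorem there is a character $\psi:G_L\to\Fpb^\times$ such that:
\begin{itemize}
\item on inertia, $\psi$ is $\omega_2^a$ at $\mathfrak p$ and $\omega^c$ at $\mathfrak p_c$;
\item $\psi$ has order $t$ on inertia at one prime above $\ell_1$, and is unramified at the other primes above $\ell_1$.
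\end{itemize}
We define
\begin{equation}\label{eq:rbar}
\taubar=\Ind_{G_L}^{G_\Q}\psi,\qquad \rbar=\ebar\otimes\taubar.
\end{equation}
The restriction $\taubar|_{G_{\Qp}}$ is the sum of unramified twists of the $\omega^c$ and an irreducible representation $\taubar_0$ with $\taubar_0|_{I_p}=\omega_2^a\oplus\omega_2^{pa}$. Since $\rbar$ is ramified at $\ell_1$, varying $\ell_1$ gives infinitely many representations.

\begin{lm}\label{lm:global}
The representation $\rbar$ is irreducible and odd, and $\rbar\otimes\omega$ is generic.
\end{lm}

\begin{proof}
Complex conjugation has eigenvalues $1$ and $-1$ on $\ebar$. So each has multiplicity $m$ on $\rbar$.

Let $J\subset G_\Q$ be the closed normal subgroup generated by inertia at $\ell_1$. It acts trivially on $A[p]$, and its image under the monomial representation $\taubar$ is the full diagonal group $\mu_t^m$. As $G_\Q$ permutes the coordinate lines transitively, $\taubar$ is irreducible. The image of $\taubar$ has order prime to $p$, so $\ebar(\ker\taubar)$ contains $\SL_2(\F_p)$. It follows that $\rbar$ is irreducible.

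The group $\GL_2(\F_p)$ is generated by the conjugates of the image of $I_p$ on $A[p]$, and the Galois closure of $L$ is unramified at $p$. We can therefore find $g\in G_\Q$ such that $\taubar(g)$ is diagonal and $g$ has eigenvalues $x,x^p$ on $A[p]$, with $x$ a generator of $\F_{p^2}^\times$. The eigenvalues of $(\rbar\otimes\omega^2)(g)$ have the form $d_ix$ and $d_ix^p$, for $1\le i\le m$.

Multiplying $g$ by elements of $J$ multiplies $(d_i)$ by arbitrary elements of $\mu_t^m$, without changing $x$ or $\omega(g)$. Consider the $2n^2$ quantities in Definition~\ref{df:generic}. Those independent of the $d_i$ equal $x^{\pm(p-1)}$, which is not in $\F_p$. Each of the others equals $\pm\omega(g)$ for at most $2t^{m-1}$ of the $t^m$ choices. Since $t>4n^2$, some choice avoids all of these equalities.
\end{proof}

\subsection{The missing weight}

Define
\[ h=(\underbrace{s+n-2,\dots,s+6,s+4}_{s+c,\ c\in C},\ s+1,\ a,\ \underbrace{n-2,\dots,6,4}_{c\in C},\ 2,\ 0),\qquad\lambda_i=h_i-(n-i). \]
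For $n=4$ this reads $h=(s+1,a,2,0)$. All differences $h_i-h_{i+1}$ are at least $2$, and $h_1\le s+n-2<p-1$. Thus $\lambda$ is $p$-restricted and lies in the lowest alcove.

\begin{lm}\label{lm:derived}
The tuple $h$ is derived from $\rbar$, and it predicts the weight $F(\lambda)$ unambiguously.
\end{lm}

\begin{proof}
Let $e,f$ be a basis of $\ebar$ with $e$ spanning the $G_{\Qp}$-stable line. Let $u,u'$ be eigenvectors for inertia in $\taubar_0$, with characters $\omega_2^a$ and $\omega_2^{pa}$. Let $u_c$ span the summand of $\taubar|_{G_{\Qp}}$ belonging to $\mathfrak p_c$. With $c$ running through $C$ in decreasing order, the basis
\[ (e\otimes u_c)_c;\quad e\otimes u,\ e\otimes u';\quad(f\otimes u_c)_c;\quad f\otimes u,\ f\otimes u' \]
is adapted to a composition series of $\rbar|_{G_{\Qp}}$, as in step (a) of \S\ref{sec:intro}.

The first two-dimensional factor contains the inertial character $\omega^s\omega_2^{pa}$. Since $a+s=p+2$, we have
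\[ s(p+1)+pa\equiv(s+1)+2p\pmod{p^2-1}. \]
So step (b) allows the labels $(s+1,2)$ for this factor. The second two-dimensional factor contains $\omega_2^a$ and receives the labels $(a,0)$. The vectors $e\otimes u_c$ and $f\otimes u_c$ receive the labels $s+c$ and $c$.

Now interchange $e\otimes u'$ and $f\otimes u$. This preserves the order within each factor. For each $w\in\{u,u',u_c\}$, inertia preserves the plane spanned by $e\otimes w$ and $f\otimes w$, and $e\otimes w$ still precedes $f\otimes w$. So inertia remains upper-triangular, as step (c) requires. The new sequence of labels is $h$. Its successive differences lie between $2$ and $p-2$, so the prediction is unambiguous.
\end{proof}

\begin{thm}\label{thm:main}
The representation $\rbar$ of \eqref{eq:rbar} is irreducible and odd, and the Ash--Doud--Pollack conjecture predicts unambiguously that it occurs in weight $F(\lambda)$. It does not occur in this weight.
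\end{thm}

\begin{proof}
The first sentence follows from Lemmas~\ref{lm:global} and~\ref{lm:derived}. Suppose that $\rbar$ occurs in weight $F(\lambda)$. Twisting the coefficients by the determinant shows that $\rbar\otimes\omega$ occurs in weight $F(\lambda_1+1,\dots,\lambda_n+1)$ \cite[Lemma 2.3]{AS}. Theorem~\ref{thm:lift} applies to this twist. It gives a lattice $T$ in a crystalline representation with Hodge--Tate weights in
\[ \cH=\{0\}\cup\{\pm(h_i+2):1\le i\le n\}, \]
such that $(\rbar\otimes\omega^2)|_{G_{\Qp}}$ is a subquotient of $T/\varpi T$. In particular, $\ebar|_{G_{\Qp}}\otimes\taubar_0\otimes\omega^2$ is such a subquotient.

We have $\cH\subseteq[-B,B]$ with $B=s+n\le p-2$. It remains to check that each $X\in\{2,4,a+2,s+3\}$ is isolated in $\cH$. Let $Y\in\cH$ be non-negative. Then $X-Y\ne\pm1$ and $|X-Y|<p-1$, so $X-Y\not\equiv\pm1\pmod p$. Also $2\le X+Y\le2p-4$, so we need only exclude $X+Y=p\pm1$. There are three cases.
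\begin{itemize}
\item If $X\le4$ or $Y\le n$, then $X+Y\le s+n+4<p-1$, because $2\alpha>n+5$.
\item If $X=Y=a+2$, then $X+Y=4\alpha+8<p-1$, because $p\ge31$.
\item Otherwise $X+Y\ge(a+2)+(s+3)=p+7$.
\end{itemize}
So $X$ is isolated. By Lemma~\ref{lm:curve}, all hypotheses of Theorem~\ref{thm:local} hold, and that theorem gives a contradiction.
\end{proof}

\end{document}
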